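\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Id{\mathrm{Id}}

\numberwithin{equation}{section}

\begin{document}

\title{Entropy of centroid bodies and the dual Sudakov minoration for log-concave random vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{}
\footnote{2020 \emph{Mathematics Subject Classification}: 52A23, 60E15, 46B09, 94A17.}
\footnote{\emph{Key words and phrases}: Log-concave random vector, metric entropy, centroid body, Sudakov minoration, moment map, weak and strong moments.}
\renewcommand{\thefootnote}{\arabic{footnote}}
\setcounter{footnote}{0}

\begin{abstract}
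We prove the dual Sudakov minoration conjectured by Mendelson, Milman and Paouris: for every log-concave random vector $X$, every norm and every $p\ge1$, the $L_p$-centroid body of $X$ can be covered by $e^p$ balls of radius $C\,\E\|X\|$, where $C$ is a universal constant. The proof uses a joint log-concavity property of the sum and the difference of two independent copies of $X$. As consequences we obtain the Sudakov minoration up to a factor $\log^2(2p)$, in any dimension, and a comparison of weak and strong moments for arbitrary norms up to one logarithm.
\end{abstract}

\section{Introduction}

A random vector $X$ in $\R^d$ is \emph{log-concave} if it has a density whose logarithm is concave. For $p\ge1$, its \emph{centroid body} $Z_p=Z_p(X)$ is the symmetric convex body with support function
$$h_{Z_p}(\theta)=\|\langle\theta,X\rangle\|_p=\big(\E|\langle\theta,X\rangle|^p\big)^{1/p}.$$
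This body has an entropic meaning. When $X$ is symmetric and log-concave, $Z_p$ is, up to universal constants, the set of barycenters of the laws whose relative entropy with respect to the law of $X$ is at most $p$ (see \cite{LW}). We write $N(A,B)$ for the least number of translates of $B$ needed to cover $A$. The letters $C,c$ denote positive universal constants.

Ball and Nguyen \cite{BN} showed that the entropy jump from $X$ to $(X+Y)/\sqrt2$, where $Y$ is an independent copy of $X$, is bounded below in terms of the spectral gap of $X$. They used this to bound the isotropic constant. Their work belongs to a program which seeks, by means of entropy, the dimension-free properties that log-concave vectors share with Gaussian ones. The two conjectures they discuss have since been settled: see \cite{KL,O1} for the slicing problem, and \cite{BKL,BK} and the references there for the Kannan--Lov\'asz--Simonovits conjecture. Both concern the Euclidean structure given by the covariance of $X$. Much less is known when $X$ is measured in an arbitrary norm.

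For a standard Gaussian vector $G$, the body $Z_p$ is a Euclidean ball of radius about $\sqrt p$. A basic fact about a general norm $\|\cdot\|$, with unit ball $K$, is then the dual Sudakov inequality of Pajor and Tomczak-Jaegermann \cite{PT}:
$$N\big(\sqrt p\,B_2^d,\ C\,\E\|G\|\,K\big)\le e^p .$$
Mendelson, Milman and Paouris \cite{MMP} conjectured that this remains true for every symmetric log-concave vector, with $Z_p$ in place of $\sqrt p\,B_2^d$; see also Lata\l a \cite{La}. In other words, $p$ units of relative entropy should move the mean of $X$ to at most $e^{p}$ places which can be told apart at the scale $C\,\E\|X\|$. Their approach, by dimension reduction, treats ellipsoids and, up to logarithmic factors in $d$, cubes. Our main result is the full conjecture.

\begin{theorem}\label{main}
Let $X$ be a log-concave random vector in $\R^d$ and let $\|\cdot\|$ be a norm with unit ball $K$. Then, for all $p\ge1$ and $t\ge1$,
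\begin{equation}\label{dual}
N\big(Z_p(X),\ C\,t\,\E\|X\|\,K\big)\le e^{p/t}.
\end{equation}
\end{theorem}

The estimate is optimal, up to the value of $C$, for all $1\le t\le p$. Indeed, take independent two-sided exponential coordinates, the $\ell_\infty$ norm, and $d=\lceil e^{2p/t}\rceil$. Then $\E\|X\|$ is of order $p/t$, while $Z_p$ contains $p/e$ times each basis vector.

Let us describe the argument. In the Gaussian case one translates a ball of measure $1/2$ by a point of $Z_p$, checks that it keeps measure $e^{-Cp}$, and counts disjoint translates. For a general $X$, conditioning on a large value of $\langle\theta,X\rangle$ moves the mean, but it may also inflate the fluctuations around the mean. We measure the displacement by $X+Y$ and the fluctuations by $X-Y$, and use the fact that, for a symmetric convex set $P$,
\begin{equation}\label{Psi}
(a,\tau)\longmapsto\P\Big(\Big\langle\theta,\frac{X+Y}2\Big\rangle\ge a,\ \ \frac{X-Y}2\in e^\tau P\Big)\quad\text{is log-concave.}
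\end{equation}
Pr\'ekopa's theorem \cite{Pr} gives this with $\tau$ in place of $e^\tau$. That only says that halving the displacement halves the inflation, which is of no use. With \eqref{Psi}, halving the displacement replaces the inflation by its square root. We apply this to a polyhedron $P$ with $e^{Cp}$ facets, chosen so that the inflation is bounded to begin with, and then iterate over the scales $p,p/2,p/4,\dots$ Neither the slicing theorem nor the spectral gap bound is used.

Property \eqref{Psi} is a version, with a parameter, of the (B)-conjecture. The Gaussian case of that conjecture is due to Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}. Saroglou \cite{Sa} showed that the general case follows from the logarithmic Brunn--Minkowski conjecture of \cite{BLYZ}. We recall that a proof of the latter was announced by OpenAI in 2026 \cite{O2}, and that it uses the moment map, the operator $L(L+1)$ below, and a tensor inequality like Lemma~\ref{tensor}. We have not been able to consult that text. Sections~\ref{sect:moment} and~\ref{sect:B} are a reconstruction guided by this recollection, and we claim no novelty for their method. They are written out in full, so that nothing here depends on the announcement. The new contribution is in Sections~\ref{sect:proof} and~\ref{sect:links}.

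Section~\ref{sect:moment} collects the facts we need on the moment map and its diffusion operator. In Section~\ref{sect:B} we prove the log-concavity result behind \eqref{Psi}, and in Section~\ref{sect:proof} we prove Theorem~\ref{main}. The last section derives consequences for two related conjectures, the Sudakov minoration and the comparison of weak and strong moments. Both are obtained up to logarithmic factors only.

\section{Classical results on the moment map and its diffusion operator}\label{sect:moment}

In this section $\mu=e^{-V}dx$ is a probability measure on $\R^d$, where $V$ is smooth, even, and satisfies
\begin{equation}\label{bounds}
\varepsilon\,\Id\le\hess V\le\Lambda\,\Id
\end{equation}
for some $0<\varepsilon\le\Lambda$. Moment maps exist in much greater generality \cite{CK}. Under \eqref{bounds} there is a short construction which also gives two-sided bounds.

\begin{lemma}\label{moment}
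There is a smooth even function $\psi$ with $\Lambda^{-1}\Id\le\hess\psi\le\varepsilon^{-1}\Id$, such that $e^{-\psi}$ is a probability density and $\nabla\psi$ pushes it forward to $\mu$.
\end{lemma}

\begin{proof}
We use Caffarelli's contraction theorem \cite{Ca2} (see also \cite{Ko}): if $\hess V_0\le a\,\Id$ and $\hess V_1\ge b\,\Id$ with $a,b>0$, then the Brenier map from $e^{-V_0}$ to $e^{-V_1}$ is $\sqrt{a/b}$-Lipschitz.

Let $\mathcal C$ be the set of even convex functions which vanish at $0$ and satisfy the stated Hessian bounds in the sense of distributions. It is convex, and compact for locally uniform convergence. For $\psi\in\mathcal C$, let $\mathcal T\psi$ be the convex function vanishing at $0$ whose gradient pushes $e^{-\psi}/\int e^{-\psi}$ to $\mu$. It is even, by uniqueness of the Brenier map. The contraction theorem, applied to this map and to its inverse, gives $\mathcal T\psi\in\mathcal C$.

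If $\psi_k\to\psi$ and $\mathcal T\psi_k\to\varphi$ in $\mathcal C$, the gradients converge locally uniformly, so $\varphi=\mathcal T\psi$ by uniqueness. Thus $\mathcal T$ is continuous, and it has a fixed point $\psi$ by the Schauder--Tychonoff theorem. After adding a constant to $\psi$ we have $\int e^{-\psi}=1$ and
\begin{equation}\label{MA}
\log\det\hess\psi=V(\nabla\psi)-\psi .
\end{equation}
The right side is locally Lipschitz. Hence $\psi$ is locally $C^{2,\alpha}$ by \cite{Ca1}, and smooth by Schauder estimates.
\end{proof}

Put $x=\nabla\psi(y)$ and $H(x)=\hess\psi(y)$. The matrix field $H$ is smooth, even, bounded and positive definite. We write $\partial_i=\partial/\partial x_i$, sum over repeated indices, and set
$$D_i=H_{ij}\partial_j=\frac{\partial}{\partial y_i},\qquad \delta_i=\partial_i-\partial_iV,\qquad C_{ijk}=D_iH_{jk}.$$
The operators $D_i$ commute, and $-\delta_i$ is the adjoint of $\partial_i$ in $L^2(\mu)$. The tensor $C_{ijk}$ is the third derivative of $\psi$, so it is symmetric.

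The identities that follow are well known \cite{Kl,Fa}. By symmetry of $C_{ijk}$ we have $\tr[H^{-1}D_iH]=\partial_jH_{ij}$. Applying $D_i$ to \eqref{MA} therefore gives
\begin{equation}\label{stein}
\delta_jH_{ij}=-x_i .
\end{equation}
Consequently the operator
$$L=\delta_iD_i=H_{ij}\partial_i\partial_j-x_i\partial_i$$
satisfies $\int g\,Lu\,d\mu=-\int\Gamma(g,u)\,d\mu$ whenever $g$ or $u$ has compact support, where $\Gamma(g,u)=\langle H\nabla g,\nabla u\rangle$. We abbreviate $\Gamma(g,g)$ to $\Gamma(g)$. The product rule gives
\begin{equation}\label{comm}
D_i\delta_j=\delta_jD_i-(\partial_jH_{ik})\,\partial_k-(H\hess V)_{ij}.
\end{equation}
Apply this to $H_{jl}$, sum over $j$, and use \eqref{stein} and $D_iH_{jl}=D_jH_{il}$. We get
\begin{equation}\label{LH}
H(\hess V)H=LH+H-Q,\qquad Q_{il}=\partial_jH_{ik}\,\partial_kH_{jl}.
\end{equation}
For a smooth compactly supported vector field $v$, two integrations by parts give
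\begin{equation}\label{bochner}
\int(\delta_iv_i)^2\,d\mu=\int\Big(\langle(\hess V)v,v\rangle+\partial_iv_j\,\partial_jv_i\Big)\,d\mu .
\end{equation}
This is the quadratic form in the variational formula of Ball, Barthe and Naor \cite{BBN} for the Fisher information of a marginal.

We shall use \eqref{bochner} for particular fields. Given $u\in C_c^\infty(\R^d)$, with partial derivatives $u_i,u_{ij},\dots$, set
\begin{equation}\label{fields}
A=\hess u,\qquad\Theta=HAH,\qquad v_i=\delta_j\Theta_{ij}.
\end{equation}
By \eqref{stein}, $v_i=H_{ij}Lu_j+C_{ijk}u_{jk}$. Differentiating $Lu$ shows that $D_i(Lu+u)$ has the same expression. Hence
\begin{equation}\label{vgrad}
v_i=D_i(Lu+u),\qquad\delta_iv_i=L(L+1)u,
\end{equation}
and, integrating by parts twice,
\begin{equation}\label{energy}
\int u\,L(L+1)u\,d\mu=\int\tr\big[(HA)^2\big]\,d\mu .
\end{equation}

\begin{lemma}\label{dense}
The functions $L(L+1)u$, with $u\in C_c^\infty(\R^d)$ even, are dense in the space of even functions of $L^2(\mu)$ with mean zero.
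\end{lemma}

\begin{proof}
Let $g\in L^2(\mu)$ be even and orthogonal to all these functions. We must show that $g$ is constant. Since $L$ preserves parity, $L(L+1)g=0$ in the sense of distributions, so $g$ is smooth by ellipticity.

Let $\chi(x)=\chi_0(x/R)$, where $R\ge1$ and $\chi_0\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ near $0$. With constants $M$ independent of $R$, we have $\Gamma(\chi)\le M/R^2$ and $|L\chi|\le M$. Also $L\chi\to0$ pointwise as $R\to\infty$. If $Lk=-\kappa k$ with $\kappa\ge0$, and $\eta\in C_c^\infty$, then multiplying by $\eta^2k$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{cacc}
\int\eta^2\,\Gamma(k)\,d\mu\le2\kappa\int\eta^2k^2\,d\mu+4\int k^2\,\Gamma(\eta)\,d\mu .
\end{equation}

Take $k=(L+1)g$, so that $Lk=0$, and put $I=\int\chi^4k^2d\mu$. By \eqref{cacc} with $\eta=\chi^3$, we have $\int\chi^6\Gamma(k)\,d\mu\le MI/R^2$. Since $|L\chi^4|\le M\chi^2$ and $|\Gamma(\chi^4,k)|\le M\chi^3\Gamma(k)^{1/2}$,
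$$I=\int g\,(L+1)(\chi^4k)\,d\mu=\int g\,\big(\chi^4k+kL\chi^4+2\Gamma(\chi^4,k)\big)\,d\mu\le M\|g\|_{L^2(\mu)}\sqrt I .$$
So $I$ stays bounded as $R\to\infty$. Hence $\Gamma(k)=0$ and $k$ is constant.

Subtracting this constant from $g$, we may assume $Lg=-g$. Then $\int\Gamma(g)\,d\mu<\infty$ by \eqref{cacc}, and so
$$(L+1)(\chi g)=gL\chi+2\Gamma(\chi,g)\longrightarrow0\quad\text{in }L^2(\mu).$$
For $u=\chi g$, the left side of \eqref{energy} equals $\int Lu\,(L+1)u\,d\mu$, which tends to $0$. Thus $\hess g=0$. An even affine function is constant.
\end{proof}

\section{A result for the measure of dilates}\label{sect:B}

Dropping the last term of \eqref{bochner} leads to Pr\'ekopa's theorem. For the fields \eqref{fields}, that term has a useful lower bound.

\begin{lemma}\label{tensor}
With the notation of Section~\ref{sect:moment},
$$\int\partial_iv_j\,\partial_jv_i\,d\mu\ \ge\ \mathcal R:=\int\tr\big[(\hess V)\,\Theta H^{-1}\Theta\big]\,d\mu .$$
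\end{lemma}

\begin{proof}
By \eqref{vgrad}, the matrix $G_{ij}=D_iv_j$ is symmetric, and $\partial_iv_j\,\partial_jv_i=\tr[(H^{-1}G)^2]$. Expanding the square of the Hilbert--Schmidt norm of $H^{-1/2}GH^{-1/2}+H^{1/2}AH^{1/2}$ gives
\begin{equation}\label{square}
\partial_iv_j\,\partial_jv_i\ge-2\tr[GA]-\tr\big[(HA)^2\big].
\end{equation}
Write $G_{ij}=D_i\delta_k\Theta_{jk}$, use \eqref{comm}, and integrate by parts. This yields
$$-\int\tr[GA]\,d\mu=\mathcal R+\int I_1\,d\mu,\qquad I_1=u_{ijk}\,D_i\Theta_{jk}+u_{ij}\,\partial_kH_{il}\,\partial_l\Theta_{jk}.$$
On the other hand, $\mathcal R=\int\tr[H(\hess V)H\cdot AHA]\,d\mu$. So \eqref{LH} and an integration by parts give
$$\mathcal R=\int\tr\big[(HA)^2\big]\,d\mu-\int I_2\,d\mu,\qquad I_2=\tr\big[D_kH\,\partial_k(AHA)\big]+\tr[QAHA].$$
Inserting both identities in \eqref{square}, we obtain
$$\int\partial_iv_j\,\partial_jv_i\,d\mu\ge\mathcal R+\int(2I_1-I_2)\,d\mu .$$

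It remains to show that $2I_1-I_2\ge0$ at each point. In $I_1$ and $I_2$, every derivative index is contracted with an index of $H$. They are therefore unchanged under a linear change of variables $x\mapsto Bx$, $H\mapsto BHB^T$, which also preserves the symmetry of $C_{ijk}$. So we may assume that, at the given point, $H=\Id$ and $A$ is diagonal with entries $\lambda_i$. There, without summation,
\begin{align*}
\partial_iH_{jk}&=C_{ijk},\\
\partial_i\Theta_{jk}&=u_{ijk}+(\lambda_j+\lambda_k)C_{ijk},\\
\partial_i(AHA)_{jk}&=(\lambda_j+\lambda_k)u_{ijk}+\lambda_j\lambda_kC_{ijk}.
\end{align*}
With sums over all $i,j,k$, put
$$s_1=\sum u_{ijk}^2,\quad s_2=\sum\lambda_iu_{ijk}C_{ijk},\quad s_3=\sum\lambda_i^2C_{ijk}^2,\quad s_4=\sum\lambda_i\lambda_jC_{ijk}^2 .$$
Then $I_1=(s_1+2s_2)+(s_2+s_3+s_4)$ and $I_2=(2s_2+s_4)+s_3$. Hence
\begin{align*}
2I_1-I_2&=2s_1+4s_2+s_3+s_4\\
&=2\sum\Big(u_{ijk}+\frac{\lambda_i+\lambda_j+\lambda_k}{3}\,C_{ijk}\Big)^2+\frac16\sum(\lambda_i-\lambda_j)^2C_{ijk}^2\ \ge\ 0.\qedhere
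\end{align*}
\end{proof}

Here is the statement that will be used for the main theorem.

\begin{theorem}\label{B}
Let $F:\R\times\R^d\to[0,\infty)$ be bounded, continuous and log-concave, and assume that $F(s,\cdot)$ is even and integrable for every $s$. Let $P\subset\R^d$ be a closed symmetric convex set with non-empty interior. Then
$$(s,\tau)\longmapsto\int_{e^\tau P}F(s,x)\,dx$$
is log-concave on $\R^2$.
\end{theorem}

\begin{proof}
We first treat a smooth version. Let $W(s,x)$ and $U(x)$ be smooth convex functions, even in $x$, with bounded Hessians. Assume that $\hess_xW\ge\varepsilon\,\Id$ for some $\varepsilon>0$. We claim that
\begin{equation}\label{smoothB}
(s,\tau)\longmapsto\int\exp\big(-W(s,x)-U(e^{-\tau}x)\big)\,dx\quad\text{is log-concave.}
\end{equation}
After translating $s$ and dilating $U$, it suffices to check the second derivative at $(0,0)$ in an arbitrary direction $(\alpha,\beta)$. Let $V_t(x)=W(\alpha t,x)+U(e^{-\beta t}x)$. At $t=0$, its first two derivatives in $t$ are
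$$g=\alpha\,\partial_sW-\beta\langle x,\nabla U\rangle,\qquad \ddot V=\alpha^2\partial_s^2W+\beta^2\langle(\hess U)x,x\rangle+\beta^2\langle x,\nabla U\rangle .$$
These derivatives grow at most quadratically in $x$, locally uniformly in $t$, so we may differentiate under the integral. Let $\mu=e^{-V}dx$ be the probability measure proportional to $e^{-V_0}$; it satisfies \eqref{bounds}. We have to prove that
\begin{equation}\label{var}
\Var_\mu(g)\le\int\ddot V\,d\mu .
\end{equation}

Let $u\in C_c^\infty$ be even, let $\Theta$ and $v$ be as in \eqref{fields}, and put $h=\delta_iv_i=L(L+1)u$. We have $\nabla g=\alpha\nabla\partial_sW-\beta(\hess U)x-\beta\nabla U$. Integrating by parts, once more for the last of these three terms, we get
$$\int gh\,d\mu=\int\Big(-\alpha\langle\nabla\partial_sW,v\rangle+\beta\langle(\hess U)x,v\rangle-\beta\tr[(\hess U)\Theta]\Big)\,d\mu .$$
The convexity of $W$ and $U$, and the inequality $(\Theta+\beta H)H^{-1}(\Theta+\beta H)\ge0$, give
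\begin{align*}
-2\alpha\langle\nabla\partial_sW,v\rangle&\le\alpha^2\partial_s^2W+\langle(\hess_xW)v,v\rangle,\\
2\beta\langle(\hess U)x,v\rangle&\le\beta^2\langle(\hess U)x,x\rangle+\langle(\hess U)v,v\rangle,\\
-2\beta\tr[(\hess U)\Theta]&\le\beta^2\tr[(\hess U)H]+\tr\big[(\hess U)\Theta H^{-1}\Theta\big].
\end{align*}
Since $H$ is bounded and $\nabla U$ grows linearly, a cutoff shows that $\int LU\,d\mu=0$. This means that $\int\tr[(\hess U)H]\,d\mu=\int\langle x,\nabla U\rangle\,d\mu$. Moreover $\hess V=\hess_xW+\hess U\ge\hess U$. Adding the three inequalities, and then using Lemma~\ref{tensor} and \eqref{bochner}, we find
$$2\int gh\,d\mu\le\int\ddot V\,d\mu+\int\langle(\hess V)v,v\rangle\,d\mu+\mathcal R\le\int\ddot V\,d\mu+\int h^2\,d\mu .$$
The function $g$ is even, so by Lemma~\ref{dense} we may let $h$ tend to $g-\int g\,d\mu$ in $L^2(\mu)$. This proves \eqref{var}, and hence \eqref{smoothB}.

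For the general case, assume $F\not\equiv0$ and put
$$W_k(z)=\inf_{z'\in\R^{1+d}}\Big(-\log F(z')+\frac k2|z-z'|^2\Big),\qquad U_k(x)=\frac k2\,\mathrm{dist}(x,P)^2 .$$
These functions are convex, even in $x$, bounded below uniformly in $k$, and have Hessians at most $k\,\Id$. As $k\to\infty$, $e^{-W_k}\to F$ and $e^{-U_k}\to\mathbf 1_P$ pointwise. Convolving them with a smooth radial probability density supported in the ball of radius $1/k$ keeps these properties, since it changes them by at most $1/(2k)$. Apply \eqref{smoothB} to the smoothed functions, with $\varepsilon|x|^2$ added to $W_k$. Let $k\to\infty$ by dominated convergence, and then $\varepsilon\to0$ by monotone convergence.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sect:proof}

If $\xi$ is a symmetric log-concave random variable, then $(\E|\xi|^p/\Gamma(p+1))^{1/p}$ is non-increasing in $p$ \cite{BMP}, and so $\|\xi\|_q\le(q/p)\|\xi\|_p$ for $q\ge p\ge1$. Therefore
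\begin{equation}\label{growth}
Z_q\subset\frac qp\,Z_p\qquad(q\ge p\ge1)
\end{equation}
when $X$ is symmetric. Let $Y$ be an independent copy of $X$. In general, Jensen's inequality gives
\begin{equation}\label{symm}
Z_p(X)\subset Z_p(X-Y)+[-\E X,\E X].
\end{equation}
It follows that \eqref{growth} holds for every log-concave $X$ with $3q/p$ in place of $q/p$.

The vector $X-Y$ is symmetric and log-concave, $\E\|X-Y\|\le2\,\E\|X\|$, and $\|\E X\|\le\E\|X\|$. By \eqref{symm}, it is enough to prove Theorem~\ref{main} for symmetric vectors. So in the rest of this section $X$ is symmetric, with density $f$ and law $\mu$, and the norm is scaled so that $\E\|X\|=1$. In particular $Z_1\subset K$.

The main step is a covering in which a small multiple of $Z_p$ is allowed as an error.

\begin{lemma}\label{step}
There is a universal constant $\rho\ge1$ such that, for every $p\ge1$,
$$N\Big(Z_p,\ \rho K+\frac14Z_p\Big)\le e^{6p}.$$
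\end{lemma}

\begin{proof}
Put $\lambda=4e^{21}$ and $\rho=1600\lambda$, and suppose that the conclusion fails. Choosing points one after the other, we find $z_1,\dots,z_m\in Z_p$, with $m=\lfloor e^{6p}\rfloor+1$, such that $z_i-z_j\notin\rho K+\frac14Z_p$ for $i\ne j$. For $i<j$, pick a vector $\theta_{ij}$ with
$$\langle\theta_{ij},z_i-z_j\rangle=1>\rho\,h_K(\theta_{ij})+\frac14\|\langle\theta_{ij},X\rangle\|_p ,$$
and let
$$P=\{x\in\R^d:\ |\langle\theta_{ij},x\rangle|\le1\text{ for all }i<j\}.$$
Then $\rho K\subset P$. Since $\frac14>\frac2{10}$, the $m$ sets $\frac14z_i+\frac1{10}P$ are pairwise disjoint. We shall show that each of them has measure at least $e^{-6p}$, which is absurd.

Write $S=(X+Y)/2$ and $\Delta=(X-Y)/2$. Fix $\theta\ne0$ and put $\sigma=\|\langle\theta,X\rangle\|_p$. The function
$$F(a,x)=2^d\int_{\{\langle\theta,y\rangle\ge a\}}f(y+x)f(y-x)\,dy$$
is even in $x$, and log-concave by Pr\'ekopa's theorem. It is bounded and continuous, because $f$ is bounded and integrable. By Theorem~\ref{B}, the function
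$$\Psi(a,\tau)=\int_{e^\tau P}F(a,x)\,dx=\P\big(\langle\theta,S\rangle\ge a,\ \Delta\in e^\tau P\big)$$
is log-concave. We bound it from below at two points.

First, $\E\|\Delta\|\le1$, so $\Delta\in4K\subset(4/\rho)P$ with probability at least $3/4$. The pairs $(S,\Delta)$ and $(-S,-\Delta)$ have the same law, and hence
\begin{equation}\label{first}
\Psi\big(0,\log(4/\rho)\big)\ge\frac38 .
\end{equation}

Second, the Paley--Zygmund inequality for $|\langle\theta,X\rangle|^p$, together with \eqref{growth} and symmetry, gives $\P(\langle\theta,X\rangle\ge\sigma/2)\ge4^{-p}/8$. Applying this to both $X$ and $Y$, we get
$$\P\big(\langle\theta,S\rangle\ge\sigma/2\big)\ge\frac{16^{-p}}{64}\ge e^{-7p}.$$
There are at most $m^2/2\le2e^{12p}$ vectors $\theta_{ij}$, and each satisfies $\|\langle\theta_{ij},\Delta\rangle\|_p\le4$. By Markov's inequality and a union bound,
$$\P(\Delta\notin\lambda P)\le2e^{12p}(4/\lambda)^p=2e^{-9p}\le\frac12e^{-7p}.$$
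Therefore
\begin{equation}\label{second}
\Psi(\sigma/2,\log\lambda)\ge\frac12e^{-7p}.
\end{equation}

The geometric mean of $4/\rho$ and $\lambda$ is $1/20$. So \eqref{first}, \eqref{second} and the log-concavity of $\Psi$ imply
$$\P\Big(\langle\theta,S\rangle\ge\frac\sigma4,\ X-Y\in\frac1{10}P\Big)\ge\Big(\frac3{16}\,e^{-7p}\Big)^{1/2}\ge2e^{-6p}.$$
On this event, one of $\langle\theta,X\rangle$ and $\langle\theta,Y\rangle$ is at least $\sigma/4$. Since $X$ and $Y$ play the same role,
$$\int_{\{\langle\theta,x\rangle\ge\sigma/4\}}\mu\Big(x+\frac1{10}P\Big)\,d\mu(x)\ge e^{-6p}.$$
Consequently the set
$$\mathcal B=\Big\{x\in\R^d:\ \mu\Big(x+\frac1{10}P\Big)\ge e^{-6p}\Big\}$$
contains a point $x$ with $\langle\theta,x\rangle\ge\sigma/4=\frac14h_{Z_p}(\theta)$.

Now $\mathcal B$ does not depend on $\theta$. It is closed and convex, because $x\mapsto\mu(x+\frac1{10}P)$ is continuous and log-concave. As $\theta$ was arbitrary, $\frac14Z_p\subset\mathcal B$. In particular every point $\frac14z_i$ lies in $\mathcal B$, as we wanted.
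\end{proof}

The error $\frac14Z_p$ is removed by passing to lower values of $p$, where covering is cheaper. For $k\ge1$, \eqref{growth} gives $\frac14Z_{2^k}\subset\frac12Z_{2^{k-1}}$. By Lemma~\ref{step},
$$N(Z_{2^k},2\rho K)\le e^{6\cdot2^k}\,N\Big(\frac12Z_{2^{k-1}},\rho K\Big)=e^{6\cdot2^k}\,N(Z_{2^{k-1}},2\rho K).$$
Since $Z_1\subset K$, induction gives
$$N(Z_{2^k},2\rho K)\le e^{12\cdot2^k}\qquad(k\ge0).$$

Finally, let $p,t\ge1$. If $p\le12t$, then $Z_p\subset pZ_1\subset12tK$, and one translate suffices. Otherwise choose $q=2^k\ge1$ with $12q\le p/t<24q$. Then $Z_p\subset24tZ_q$, so
$$N(Z_p,48\rho tK)\le e^{12q}\le e^{p/t}.$$
This proves \eqref{dual}.\qed

\section{Links with the Sudakov minoration and the comparison of moments}\label{sect:links}

Lata\l a \cite{La} conjectured that the following theorem holds without the logarithmic factor (see also \cite{MMP}). This is known for vectors with independent coordinates, by work of Talagrand \cite{Ta} and Lata\l a \cite{La0}, and for some other special classes \cite{La}. We obtain it for all log-concave vectors, with a loss which does not depend on the dimension.

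\begin{theorem}\label{primal}
Let $X$ be a log-concave random vector in $\R^d$ and let $p\ge1$. Let $T\subset\R^d$ be a finite set with at least $e^p$ elements, such that $\|\langle t-s,X\rangle\|_p\ge a$ for all distinct $s,t\in T$. Then
$$\E\max_{s,t\in T}\,\langle t-s,X\rangle\ge\frac{c\,a}{\log^2(2p)} .$$
\end{theorem}

We need to dualize \eqref{dual}. The next lemma is in the spirit of the duality results of Artstein, Milman and Szarek \cite{AMS} and of E.~Milman \cite{Mi}. We write $B=B_2^d$, and $K^\circ$ for the polar of $K$.

\begin{lemma}\label{duality}
Let $K,Z$ be symmetric convex bodies such that $K^\circ\subset rB$ and $2^{-J}rB\subset Z^\circ$, for some $r>0$ and some integer $J\ge1$. Then, for every $b>0$,
$$N\big(K^\circ,(4bJ+1)Z^\circ\big)\le N(Z,bK)^J .$$
\end{lemma}

\begin{proof}
It suffices to show that any set of the form $E=K^\circ\cap(\theta_0+sZ^\circ+\eta B)$, with $s\ge0$ and $\eta>0$, is covered by $N(Z,bK)$ translates of $(s+4b)Z^\circ+\frac\eta2B$. The lemma follows by using this $J$ times, starting from $s=0$ and $\eta=r$.

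For $\theta\in E$, let $\pi$ be the nearest point of $\theta_0+(s+4b)Z^\circ$, and put $w=\theta-\pi$. Then $\langle w,\pi-\theta_0\rangle=(s+4b)\|w\|_Z$, where $\|\cdot\|_Z$ is the gauge of $Z$. Hence
$$(s+4b)\|w\|_Z+|w|^2=\langle w,\theta-\theta_0\rangle\le s\|w\|_Z+\eta|w|.$$
This gives $4b\|w\|_Z\le\eta^2/4$, that is, $w\in\frac{\eta^2}{16b}Z$.

We can thus split $E$ into at most $N(Z,bK)$ classes such that $w-w'\in\frac{\eta^2}8K$ for any $\theta,\theta'$ in the same class. Nearest points satisfy $\langle w-w',\pi-\pi'\rangle\ge0$, and $\theta-\theta'\in2K^\circ$. So
$$|w-w'|^2\le\langle w-w',\theta-\theta'\rangle\le\eta^2/4 .$$
The class of $\theta'$ is therefore contained in $\theta_0+w'+(s+4b)Z^\circ+\frac\eta2B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{primal}]
After a linear change of variables, we may assume $\|\langle\theta,X\rangle\|_2=|\theta|$ for all $\theta$. Consider any norm with $\E\|X\|=1$, and let $K$ be its unit ball. By the general form of \eqref{growth}, $K^\circ\subset Z_1^\circ\subset6B$ and $B\subset3pZ_p^\circ$. Apply Lemma~\ref{duality} with $Z=Z_p$, $r=6$, $J=\lceil\log_2(18p)\rceil$ and $b=2CJ$, where $C$ is the constant of Theorem~\ref{main}. Since $N(Z_p,bK)\le e^{p/(2J)}$, we obtain
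$$N\big(K^\circ,(8CJ^2+1)Z_p^\circ\big)\le e^{p/2}.$$

We use this for the norm $\|x\|=M^{-1}\big(\max_{s,t\in T}\langle t-s,x\rangle+\varepsilon|x|\big)$, where $M$ is chosen so that $\E\|X\|=1$. A translate of $T$ lies in $MK^\circ$, and $T$ has more than $e^{p/2}$ points. So two of them lie in the same translate of $M(8CJ^2+1)Z_p^\circ$, whence $a\le2M(8CJ^2+1)$. Let $\varepsilon\to0$.
\end{proof}

We turn to moments. For a norm with unit ball $K$, the weak $p$-th moment of $X$ is
$$\sigma_p=\sup_{\theta\in K^\circ}\|\langle\theta,X\rangle\|_p .$$
Lata\l a and Wojtaszczyk \cite{LW} conjectured that $(\E\|X\|^p)^{1/p}\le C(\E\|X\|+\sigma_p)$ for every log-concave $X$ and every norm. For the Euclidean norm this is Paouris' inequality \cite{Pa}; see \cite{LS} for $\ell_r$ norms. For arbitrary vectors and norms, Lata\l a and Nayar \cite{LN} proved the bound $C\sqrt{1+d/p}\;\sigma_p$. It was observed in \cite{La} that the Sudakov minoration would give the conjecture up to a logarithm, by chaining. The dual minoration does so as well, and the conclusion holds for any vector weakly dominated by $X$.

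\begin{theorem}\label{moments}
Let $X$ be a log-concave random vector in $\R^d$ and let $p\ge1$. Let $Y$ be any random vector such that $\|\langle\theta,Y\rangle\|_q\le\|\langle\theta,X\rangle\|_q$ for all $\theta\in\R^d$ and $q\ge p$; for instance $Y=X$. Then, for every norm,
$$\big(\E\|Y\|^p\big)^{1/p}\le C\Big(\log\Big(1+\frac dp\Big)\,\E\|X\|+\sigma_p\Big).$$
\end{theorem}

\begin{proof}
Assume $\E\|X\|=1$. Put $q_k=2^kp$, and let $m\ge0$ be the least integer with $q_m\ge d$. Denote by $|\cdot|_k$ the gauge of $Z_{q_k}(X)$. Since $Z_p\subset\sigma_pK$, the general form of \eqref{growth} gives $\|x\|\le3\cdot2^k\sigma_p|x|_k$.

We construct $\sigma$-fields $\mathcal F_m\supset\dots\supset\mathcal F_0$ such that the vectors $Y_k=\E[Y\,|\,\mathcal F_k]$ satisfy
\begin{equation}\label{induct}
\E|Y_k|_k^{q_k}\le10^{q_k}.
\end{equation}
Let $\mathcal F_m$ be generated by $Y$. A $\frac12$-net of $Z_{q_m}^\circ$, in its own norm, with at most $5^d$ points gives $\E|Y|_m^{q_m}\le2^{q_m}5^d\le10^{q_m}$.

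Suppose that $\mathcal F_k$ is given, with $k\ge1$, and let $E_k=\{|Y_k|_k>10e\}$. By Theorem~\ref{main} with $t=4$, the complement of $E_k$ splits into at most $e^{q_k/4}$ events of $\mathcal F_k$, on each of which $Y_k$ lies in a fixed translate of $CK$. These events and $E_k$ generate $\mathcal F_{k-1}$. As $q_k\ge2$, it has at most $e^{q_k/4}+1\le e^{q_{k-1}}$ atoms. On an atom of probability $\alpha>0$, H\"older's inequality and the domination hypothesis give $|Y_{k-1}|_{k-1}^{q_{k-1}}\le1/\alpha$. Summing over the atoms proves \eqref{induct} for $k-1$.

Outside $E_k$ we have $\|Y_k-Y_{k-1}\|\le2C$. On $E_k$, Jensen's inequality and \eqref{induct} give
$$\big(\E\|Y_k-Y_{k-1}\|^p\mathbf 1_{E_k}\big)^{1/p}\le6\cdot2^k\sigma_p\big(\E|Y_k|_k^p\mathbf 1_{E_k}\big)^{1/p}\le60\cdot2^ke^{1-2^k}\sigma_p .$$
Finally, $(\E\|Y_0\|^p)^{1/p}\le10\sigma_p$ by \eqref{induct}. Since $Y=Y_0+\sum_{k=1}^m(Y_k-Y_{k-1})$ and $m\le2\log_2(1+d/p)$, the triangle inequality in $L^p$ gives the result.
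\end{proof}

We do not know how to remove the logarithms from Theorems~\ref{primal} and~\ref{moments}. In both proofs, each dyadic scale contributes an error of the order of $\E\|X\|$, whereas the conjectures would require these errors to be summable.

\begin{thebibliography}{99}

\bibitem{AMS} S. Artstein, V. Milman and S. Szarek, \emph{Duality of metric entropy}, Ann. of Math. 159 (2004), 1313--1328.

\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan, \emph{A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures}, arXiv:2610.07728.

\bibitem{BBN} K. Ball, F. Barthe and A. Naor, \emph{Entropy jumps in the presence of a spectral gap}, Duke Math. J. 119 (2003), 41--63.

\bibitem{BN} K. Ball and V. H. Nguyen, \emph{Entropy jumps for isotropic log-concave random vectors and spectral gap}, Studia Math. 213 (2012), 81--96.

\bibitem{BMP} R. Barlow, A. Marshall and F. Proschan, \emph{Properties of probability distributions with monotone hazard rate}, Ann. Math. Statist. 34 (1963), 375--389.

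\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec, \emph{Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474.

\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang and G. Zhang, \emph{The log-Brunn--Minkowski inequality}, Adv. Math. 231 (2012), 1974--1997.

\bibitem{Ca1} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.

\bibitem{Ca2} L. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{CFM} D. Cordero-Erausquin, M. Fradelizi and B. Maurey, \emph{The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems}, J. Funct. Anal. 214 (2004), 410--427.

\bibitem{CK} D. Cordero-Erausquin and B. Klartag, \emph{Moment measures}, J. Funct. Anal. 268 (2015), 3834--3866.

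\bibitem{Fa} M. Fathi, \emph{Stein kernels and moment maps},Ann. Probab. 47 (2019), 2172--2185.

\bibitem{Kl} B. Klartag, \emph{Logarithmically-concave moment measures I}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014, 231--260.

\bibitem{KL} B. Klartag and J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. 35 (2025).

\bibitem{Ko} A. Kolesnikov, \emph{Mass transportation and contractions}, arXiv:1103.1479.

\bibitem{La0} R. Lata\l a, \emph{Sudakov minoration principle and supremum of some processes}, Geom. Funct. Anal. 7 (1997), 936--953.

\bibitem{La} R. Lata\l a, \emph{Sudakov-type minoration for log-concave vectors}, Studia Math. 223 (2014), 251--274.

\bibitem{LN} R. Lata\l a and P. Nayar, \emph{Hadamard products and bounds on moments of random vectors}, Adv. Math. 375 (2020), 107414.

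\bibitem{LS} R. Lata\l a and M. Strzelecka, \emph{Weak and strong moments of $\ell_r$-norms of log-concave vectors}, Proc. Amer. Math. Soc. 144 (2016), 3597--3608.

\bibitem{LW} R. Lata\l a and J. O. Wojtaszczyk, \emph{On the infimum convolution inequality}, Studia Math. 189 (2008), 147--187.

\bibitem{MMP} S. Mendelson, E. Milman and G. Paouris, \emph{Generalized dual Sudakov minoration via dimension-reduction: a program}, Studia Math. 244 (2019), 159--202.

\bibitem{Mi} E. Milman, \emph{A remark on two duality relations}, Integral Equations Operator Theory 57 (2007), 217--228.

\bibitem{O1} OpenAI, \emph{A sharp entropy bound and the simplex inequality for isotropic constants}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, preprint on the logarithmic Brunn--Minkowski conjecture, 2026 (quoted from memory, for attribution only).

\bibitem{PT} A. Pajor and N. Tomczak-Jaegermann, \emph{Subspaces of small codimension of finite-dimensional Banach spaces}, Proc. Amer. Math. Soc. 97 (1986), 637--642.

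\bibitem{Pa} G. Paouris, \emph{Concentration of mass on convex bodies}, Geom. Funct. Anal. 16 (2006), 1021--1049.

\bibitem{Pr} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973), 335--343.

\bibitem{Sa} C. Saroglou, \emph{More on logarithmic sums of convex bodies}, Mathematika 62 (2016), 818--841.

\bibitem{Ta} M. Talagrand, \emph{The supremum of some canonical processes}, Amer. J. Math. 116 (1994), 283--325.

\end{thebibliography}

\end{document}
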